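\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def \R {\mathbb{R}}
\def \A {\mathcal{A}}
\def \LL {\mathcal{L}}
\def \dist {\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\title[Critical points and the no-sign infinity obstacle problem]{Optimal regularity at critical points\\ and the no-sign infinity obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension, that infinity harmonic functions are $C^{1,\frac13}$ at their critical points, and we extend this sharp estimate to the infinity obstacle problem with no sign condition and H\"older right-hand side. The main tool is a new maximum principle, which also yields a three spheres theorem and strong unique continuation.
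\end{abstract}


\keywords{Infinity Laplacian; obstacle problem; critical points; optimal regularity; unique continuation}

\subjclass[2020]{35B65, 35B60, 35R35, 35J70}

\maketitle

\section{Introduction}

Aronsson's function $|x_1|^{4/3}-|x_2|^{4/3}$ shows that viscosity solutions of
$$\Delta_\infty u := D^2u\,Du\cdot Du=0$$
need not be better than $C^{1,\frac13}$, and it has long been conjectured that they are never worse. In the plane, after the $C^{1,\alpha}$ estimate of Evans and Savin \cite{ESa}, the conjecture was recently proved by Xu \cite{X}, who also described the critical points completely. Uniform planar estimates below the endpoint are given in \cite{STU}. Much less is known in $\R^n$ for $n\ge3$. Solutions are everywhere differentiable, by Evans and Smart \cite{ESm}, and a recent preprint of OpenAI \cite{O} proves a $C^{1,\alpha}$ estimate with a non-explicit exponent $\alpha(n)>0$.

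The exponent $\frac13$ was reached in all dimensions by Rossi, Teixeira and Urbano \cite{RTU} at a special class of critical points. They show that if $u\ge0$ solves the obstacle problem $\Delta_\infty u=f$ in $\{u>0\}$, then $u\le Cr^{4/3}$ within distance $r$ of the free boundary. The proof rests on the sign of $u$, through Harnack's inequality, and later results of this type, such as \cite{ALT, AS}, also concern nonnegative solutions. In this paper we remove the sign condition, and we treat all critical points, on the free boundary or not. For the no-sign obstacle problem
$$\Delta_\infty u=f \ \text{ in } \Omega, \qquad u=|Du|=0 \ \text{ in } B_1\setminus\Omega,$$
with $f$ H\"older continuous and of arbitrary sign, we prove in Theorem \ref{thm main} that
$$Du(x_0)=0 \quad \Longrightarrow \quad \sup_{B_r(x_0)}|u-u(x_0)|\le C\,r^{4/3}.$$
If $f$ is only bounded, every exponent below $\frac43$ is attained. An example shows that the endpoint can then fail, even for continuous positive $f$. For the Laplacian, the corresponding passage to the no-sign problem is carried out in \cite{CKS, ALS}.

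\medskip

The main difficulty is already present when $f\equiv0$. In section \ref{S amp} we attach to an infinity harmonic function an explicit quantity, its amplitude, and show that it obeys a maximum principle. As a result, $M(r)=\max_{\overline B_r}|u-u(0)|$ satisfies Hadamard's three spheres inequality, up to the factor $2e$, in every dimension. In particular, a nonconstant solution cannot vanish to infinite order. This answers a question of Lindqvist \cite{Lq}, settled in the plane in \cite{X}. In section \ref{S crit} we show that the order of vanishing never lies strictly between $1$ and $\frac43$, and we deduce that $M(r)\le 2e\,(r/R)^{4/3}M(R)$ at a critical point. The obstacle problem is treated in section \ref{S obs}, and two explicit examples are collected in an appendix.

\medskip

The amplitude is a $P$-function. Auxiliary functions of this kind were used for the infinity Laplacian in \cite{E, CF}, and we handle ours by doubling variables, in the spirit of Barles' weak Bernstein method \cite{Ba}. It is designed to be constant on Aronsson's homogeneous solutions \cite{A}, whose cusped streamlines are also central in \cite{X}. The last step of Proposition \ref{gap} is modelled on the critical point argument in the diameter sphere theorem of Riemannian geometry.

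We do not prove the full conjecture: $C^{1,\frac13}$ regularity at points where $Du\neq0$ remains open for $n\ge3$. The preprint \cite{O} is used in section \ref{S obs}, and once in section \ref{S crit}, to know that the order of vanishing at a critical point exceeds $1$. The three spheres theorem, unique continuation and the gap $(1,\frac43)$ do not depend on it.

\section{The amplitude and a three spheres theorem} \label{S amp}

Throughout, $n\ge2$ and equations are understood in the viscosity sense. We use Jensen's comparison principle \cite{J} and the following facts from \cite{CEG, ESm}. An infinity harmonic function is locally Lipschitz and everywhere differentiable. For either sign, the quotient $t^{-1}\max_{\partial B_t(x)}\pm(u-u(x))$ is nondecreasing in $t$, and
\begin{equation}\label{slope}
\max_{\partial B_t(x)}\pm(u-u(x))\ge t\,|Du(x)|.
\end{equation}
Consequently, if infinity harmonic functions $u_j$ converge locally uniformly to $u$ and $x_j\to x$, then
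\begin{equation}\label{usc}
\limsup_{j\to\infty}|Du_j(x_j)|\le|Du(x)|.
\end{equation}

For a smooth solution, $|Du|$ is constant along streamlines, and their curvature vector is $D|Du|/|Du|$. Our first lemma is a weak form of these two facts. We write $X[\xi]=X\xi\cdot\xi$.

\begin{lemma}\label{touch}
Let $u$ be infinity harmonic near $x_0$ and let $\Theta(x,z)>0$ be smooth near $(x_0,u(x_0))$. Suppose that $|Du|\le\Theta(x,u)$ near $x_0$, with equality at $x_0$. Then there is a unit vector $\nu$ such that, at $(x_0,u(x_0))$, the vector $N=D_x\Theta+\Theta\Theta_z\nu$ satisfies
$$N\cdot\nu=0 \qquad\text{and}\qquad \Theta\,D^2\Theta[(\nu,\Theta)]+|N|^2\ge0.$$
\end{lemma}

\begin{proof}
For $x,x'$ in a small closed ball $B$ about $x_0$, write $d=|x-x'|$, $\bar x=\frac12(x+x')$ and $\bar z=\frac12(z+z')$, where $z=u(x)$ and $z'=u(x')$. Integrating along the segment, we find $K$ such that $z-z'\le d\,\Theta(\bar x,\bar z)+(K-1)d^2$. For small $\eta>0$, set
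$$\Gamma(\bar x,\bar z)=\Theta(\bar x,\bar z)+|\bar x-x_0|^4-\eta,\qquad \Psi(x,x',z,z')=d\,\Gamma(\bar x,\bar z)+Kd^2,$$
and maximize $u(x)-u(x')-\Psi(x,x',u(x),u(x'))$ over $B\times B$. The maximum is positive, since $|Du(x_0)|=\Theta(x_0,u(x_0))$, and the function is at most $d(\eta-|\bar x-x_0|^4-d)$. So at a maximum point $0<d<\eta$ and $|\bar x-x_0|^4<\eta$.

At that point let $\nu=(x-x')/d$, $p=Du(x)$, $q=Du(x')$ and $N=D_{\bar x}\Gamma+\Gamma\Gamma_{\bar z}\nu$. The first order conditions give
$$p=(\Gamma+2Kd)\nu+\tfrac d2N+O(d^2),\qquad q=(\Gamma+2Kd)\nu-\tfrac d2N+O(d^2).$$
Now expand $\Psi$ to second order. In the quadratic terms, the increments of $u$ can be replaced by their linear parts. Hence the function $(1-\Psi_z)u(x)-(1+\Psi_{z'})u(x')$, with its two positive coefficients frozen, has a superjet whose second order part is
$$(\xi,\xi')\mapsto D^2\Psi[(\xi,\xi',p\cdot\xi,q\cdot\xi')].$$
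By the theorem of sums \cite[Theorem 3.2]{CIL} and the equation, this form is nonnegative at $\xi=(1+\tau)p$, $\xi'=(1-\tau)q$, for $|\tau|\le1$. Denoting by dots the derivatives along the corresponding straight line, we have
$$0\le\ddot\Psi=(\Gamma+2Kd)\ddot d+2\dot d\,\dot\Gamma+d\,\ddot\Gamma+2K\dot d^{\,2},$$
where, with $N^\perp=N-(N\cdot\nu)\nu$,
\begin{align*}
\dot d&=2\tau\Gamma+d\,N\cdot\nu+O(|\tau|d+d^2), & \ddot d&=d\,|N^\perp|^2+O(d^2),\\
\dot\Gamma&=\Gamma\,N\cdot\nu+O(d), & \ddot\Gamma&=\Gamma^2D^2\Gamma[(\nu,\Gamma)]+O(d).
\end{align*}
Let $\eta\to0$ along a sequence for which $\nu$ converges. For fixed $\tau$ we get $\tau\,N\cdot\nu+2K\tau^2\ge0$, and so $N\cdot\nu=0$ in the limit. Taking $\tau=0$ and dividing by $d$ before passing to the limit gives the second assertion.
\end{proof}

Fix $k>1$. For $r>0$, $z\in\R$ and $\lambda\ge0$, define
\begin{equation}\label{def amp}
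\A_k(r,z,\lambda)=\frac{\ell}{r^k}\left(\frac{k-1}{k-z^2/\ell^2}\right)^{\frac{k-1}2},\qquad \ell=\max\Big\{|z|,\frac{r\lambda}{k}\Big\},
\end{equation}
with $\A_k=0$ if $\ell=0$. This function is continuous, nondecreasing in $\lambda$ and homogeneous of degree one in $(z,\lambda)$, and
\begin{equation}\label{amp bounds}
|z|\le r^k\A_k\le\ell .
\end{equation}
The \emph{amplitude} of $u$ is
$$\A_k[u](x)=\A_k\big(|x|,u(x),|Du(x)|\big),\qquad x\neq0.$$
By \eqref{usc}, it is upper semicontinuous when $u$ is infinity harmonic.

To describe the condition $\A_k\le1$, we write $r=|x|$ and, for $\lambda>0$,
$$\mu=\frac1{k-1},\qquad s=\frac z\lambda,\qquad b=\frac1k\Big(\frac\lambda k\Big)^\mu,\qquad y^2=b^2-s^2,$$
$$F_0(x,z,\lambda)=|x|^2-ks^2-k(k-1)b^2.$$
We have $y^2\ge0$ exactly when $\lambda\ge\lambda_*(z):=k|z|^{1-1/k}$, and we then take $y\ge0$. Since $\lambda\partial_\lambda F_0=-2ky^2$, on this range $F_0$ is strictly decreasing in $\lambda$, starting from the value $r^2-|z|^{2/k}$. If $|z|\le r^k$, it therefore has a unique zero $\lambda=\Lambda(r,z)$ there. When $r\lambda\ge k|z|$, the inequality $\A_k\le1$ is a rearrangement of $F_0\ge0$, and it follows that
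$$\A_k(r,z,\lambda)\le1\quad\Longleftrightarrow\quad |z|\le r^k\ \text{ and }\ \lambda\le\Lambda(r,z).$$
The function $\Lambda$ is continuous and positive, it is smooth where $|z|<r^k$, and $\Lambda(r,\pm r^k)=kr^{k-1}$.

Suppose that $u$ is infinity harmonic and $\A_k[u]\le1$ in an open subset of $\R^n\setminus\{0\}$. The \emph{contact set}
$$E=\{\A_k[u]=1\}=\{|Du|=\Lambda(r,u)\}$$
is relatively closed, and $x\mapsto\hat x:=(x,u(x),|Du(x)|)$ is continuous on it. For $x\in E$, we have $y=0$ at $\hat x$ if and only if $|u(x)|=|x|^k$.

Given a unit vector $\nu$, we let the operators
$$T=\lambda\partial_\lambda,\qquad V=\nu\cdot D_x+\lambda\partial_z,\qquad Z=x\cdot D_x+kz\partial_z,$$
$$\LL=(k-1)T+ky^2V^2-6ksV+2Z$$
act on functions of $(x,z,\lambda)$. The next result, which restricts the shape of $E$, is the basis of the paper.

\begin{proposition}\label{contact}
In this setting, let $x_0\in E$ and let $\phi$ be smooth near $\hat x_0$. If $x\mapsto\phi(\hat x)$ has a local maximum on $E$ at $x_0$, then there is a unit vector $\nu$ such that, at $\hat x_0$,
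$$x\cdot\nu=ks,\qquad y\,V\phi=0,\qquad \LL\phi\le0.$$
\end{proposition}

\begin{proof}
It suffices to obtain the first and third conditions. Indeed, applied to $e^{K\phi}$ they give $\LL\phi+Kky^2(V\phi)^2\le0$ for some $\nu=\nu_K$, and we can let $K\to\infty$.

Suppose then that $\LL\phi(\hat x_0)>0$ for all unit vectors $\nu$ with $x_0\cdot\nu=ks$. We may assume that $\phi(\hat x_0)=0$ and, after subtracting $|x-x_0|^4$, that the maximum is strict. Choose a small closed ball $\mathcal N\subset\R^{n+2}$ about $\hat x_0$ and $c>0$ such that, for all small $\eta>0$,
\begin{equation}\label{strict}
\LL\phi-(3k-1)(\phi+\eta)\ge c\quad\text{in }\mathcal N,\ \text{ whenever }|x\cdot\nu-ks|\le c.
\end{equation}
The set
$$\Sigma=\big\{(x,u(x),\lambda)\in\mathcal N:\ \lambda_*(u(x))\le\lambda\le|Du(x)|\big\}$$
is compact. On it $F_0\ge0$, with equality only at points $\hat x$ with $x\in E$. Fix $\eta$ so small that $\phi+\eta<0$ on $\Sigma\cap\partial\mathcal N\cap\{F_0=0\}$, and put
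$$g=\delta(\phi+\eta),\qquad G=gy^3,\qquad F=F_0-G.$$
If $\delta>0$ is small, then $F\ge0$ on $\Sigma\cap\partial\mathcal N$.

\smallskip

\emph{Step 1: $F\ge0$ on $\Sigma$, for small $\delta$.} Otherwise $F$ has a negative minimum $-\varepsilon$ on $\Sigma$, at an interior point of $\mathcal N$. At this point $g>0$ and $y>0$, and
$$Ty^3=3y(\mu b^2+s^2),\quad Vy^3=-3sy,\quad V^2y^3=\frac{3s^2}y-3y,\quad Zy^3=-3ks^2y.$$
In particular, $-TF=2ky^2+y^3Tg+3gy(\mu b^2+s^2)>0$ for small $\delta$. The equation $F=-\varepsilon$ thus defines a smooth function $\lambda=\Theta(x,z)$, and by minimality $\Theta$ satisfies the hypothesis of Lemma \ref{touch}. By implicit differentiation, the lemma provides a unit vector $\nu$ with
$$VF=0\qquad\text{and}\qquad \mathcal E:=(V^2F)(TF)-|D_xF|^2+\lambda^2F_z^2\le0.$$
The first relation reads $2(x\cdot\nu-ks)=VG=O(\delta)$, so \eqref{strict} applies. To compute $\mathcal E$, we use
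$$V^2F=-2(k-1)-V^2G,\qquad TF=-2ky^2-TG,\qquad \lambda F_z=-2ks-\lambda G_z,$$
together with $D_xF=2x-D_xG$ and $|x|^2=k^2s^2+k(k-1)y^2+G-\varepsilon$. This gives
\begin{align*}
\mathcal E&=4\varepsilon+2\big[(k-1)TG+ky^2V^2G+2ZG-2G\big]\\
&\qquad+(V^2G)(TG)-|D_xG|^2+\lambda^2G_z^2 .
\end{align*}
In the bracket, the terms of order $y$ cancel, and what remains is exactly $y^3(\LL g-(3k-1)g)\ge c\,\delta y^3$. Moreover, $|D_xG|^2\le C\delta^2y^6$ and
$$(V^2G)(TG)\ge9g^2s^2(\mu b^2+s^2)-Cg\delta y^2-C\delta^2y^4\ge-C\delta^2y^4.$$
The last inequality follows from Young's inequality if $s^2\ge b^2/2$, and otherwise from $y^2\ge b^2/2$ and $g\le C\delta$. Therefore $\mathcal E\ge2c\delta y^3-C\delta^2y^4>0$ for small $\delta$, a contradiction.

\smallskip

\emph{Step 2: conclusion.} Since $F(\hat x_0)=-\delta\eta y^3$, we must have $y=0$ at $\hat x_0$. Changing the sign of $u$ if needed, $u(x_0)=a(|x_0|)$, where $a(r)=r^k$. Put $W=a(|x|)-u\ge0$. We claim that, near $x_0$,
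\begin{equation}\label{too flat}
|Du|\le a'(|x|)+CW^{2/3}.
\end{equation}
As $\lambda_*(u)\le a'(|x|)$, we may assume that $|Du(x)|\ge\lambda_*(u(x))$. Then $\hat x\in\Sigma$ and $\hat x$ is close to $\hat x_0$, because $\lambda_*$ and $\Lambda$ agree at $x_0$. Step 1 gives $y^3\le CF_0\le C(|x|^2-u^{2/k})\le CW$. Since $\partial_\lambda(y^2)>0$, we also have $|Du|-\lambda_*(u)\le Cy^2$, and \eqref{too flat} follows.

Let $\nu_0=x_0/|x_0|$ and $\lambda_0=a'(|x_0|)=|Du(x_0)|$. For small $t>0$, \eqref{slope} gives points $x_\pm=x_0\pm t\nu_\pm$, with $|\nu_\pm|=1$, such that $\pm(u(x_\pm)-u(x_0))\ge\lambda_0t$. Let $w$ be the maximum of $W$ on the triangle with vertices $x_-,x_0,x_+$, and let $\sigma=t+w^{2/3}$. On this triangle $|Du|\le\lambda_0+C\sigma$.

From $u(x_+)\le a(|x_+|)$ we get $|\nu_+-\nu_0|^2\le Ct$. From
$$2\lambda_0t\le u(x_+)-u(x_-)\le(\lambda_0+C\sigma)\,t\,|\nu_++\nu_-|$$
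we get $|\nu_+-\nu_-|^2\le C\sigma$. Hence $1-\nu_\pm\cdot\nu_0\le C\sigma$. If $x$ lies in the triangle, then $x_+-x$ is a combination of $\nu_+$ and $\nu_-$ with coefficients in $[0,t]$, so that $|x_+-x|\le\nu_0\cdot(x_+-x)+Ct\sigma$. It follows that
\begin{align*}
u(x)&\ge u(x_+)-(\lambda_0+C\sigma)|x_+-x|\\
&\ge u(x_0)+\lambda_0\nu_0\cdot(x-x_0)-Ct\sigma\ge a(|x|)-Ct\sigma.
\end{align*}
Thus $w\le Ct^2+Ctw^{2/3}$, which yields $w\le Ct^2$ and $\sigma\le Ct$. Now $|x_0-\tau\nu_-|=|x_0|-\tau+O(t^2)$ for $0\le\tau\le t$. Integrating \eqref{too flat} along this segment, we obtain
$$\lambda_0t\le u(x_0)-u(x_-)\le\lambda_0t-\tfrac12a''(|x_0|)\,t^2+Ct^{7/3},$$
which is false for small $t$.
\end{proof}

\begin{theorem}[Maximum principle for the amplitude]\label{max pr}
Let $D$ be a bounded open set with $0\notin\overline D$, and let $u$ be infinity harmonic in a neighbourhood of $\overline D$. Then, for every $k>1$,
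$$\max_{\overline D}\A_k[u]=\max_{\partial D}\A_k[u].$$
\end{theorem}

\begin{proof}
If not, multiply $u$ by a constant so that the left-hand side equals $1$. Then $E$ is a nonempty compact subset of $D$, and $\phi=\lambda$ attains a maximum on it. But $\LL\phi=(k-1)\lambda>0$, contrary to Proposition \ref{contact}.
\end{proof}

For $u$ infinity harmonic in a ball about the origin, we keep the notation $M(r)=\max_{\overline B_r}|u-u(0)|$.

\begin{theorem}[Three spheres]\label{three}
Let $u$ be infinity harmonic near $\overline B_{r_2}$, and let $0<r_1<r<r_2$. Then, for every $k\ge1$,
\begin{equation}\label{3k}
\frac{M(r)}{r^k}\le2e\,\max\left\{\frac{M(r_1)}{r_1^k},\frac{M(r_2)}{r_2^k}\right\}.
\end{equation}
Consequently, $M(r)\le2e\,M(r_1)^{t}M(r_2)^{1-t}$, where $r=r_1^tr_2^{1-t}$.
\end{theorem}

\begin{proof}
We may assume that $u(0)=0$ and $k>1$. Let $q=1+\frac1k$, so that $q^k\le e$, and let $h(\rho)=\max_{\partial B_\rho}\A_k[u]$. By \eqref{slope}, $\rho|Du|/k\le2M(q\rho)$ on $\partial B_\rho$. Thus \eqref{amp bounds} gives
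\begin{equation}\label{h and M}
\frac{M(\rho)}{\rho^k}\le h(\rho)\le2e\,\frac{M(q\rho)}{(q\rho)^k}.
\end{equation}
If $r\le r_2/q$, apply Theorem \ref{max pr} in the annulus $r_1/q<|x|<r_2/q$. If $r>r_2/q$, then \eqref{3k} is immediate.

When $M(r_1)>0$, the last assertion follows by choosing $k$ so that the two terms in \eqref{3k} agree; this $k$ is at least $1$ because $M(\rho)/\rho$ is nondecreasing. When $M(r_1)=0$, let $k\to\infty$.
\end{proof}

If $k\ge1$ and $\liminf_{r\to0}M(r)/r^k=0$, then \eqref{3k} gives $M(r)\le2e\,(r/R)^kM(R)$ for $r<R$. It follows that the \emph{order of vanishing}
$$\kappa=\lim_{r\to0}\frac{\log M(r)}{\log r}\in[1,\infty]$$
exists, and that
\begin{equation}\label{order}
M(r)\le2e\,\Big(\frac rR\Big)^{\kappa}M(R),\qquad 0<r<R.
\end{equation}

\begin{corollary}[Strong unique continuation]\label{ucp}
Let $u$ be infinity harmonic in a connected open set. If $u-u(x_0)$ vanishes to infinite order at some point $x_0$, then $u$ is constant.
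\end{corollary}

\begin{proof}
By \eqref{order}, $u$ is constant on every ball centred at $x_0$ and contained in the domain. A chain of balls completes the proof.
\end{proof}

\section{Vanishing order and $C^{1,\frac13}$--behavior at critical points}\label{S crit}

We shall compare with Aronsson's homogeneous solutions. Let
$$m=\sqrt{\frac k{k-1}},\qquad \beta=\pi\Big(1-\frac1m\Big).$$
Given a unit vector $P$, write $x=r(\cos\theta\,P+\sin\theta\,\xi)$, where $\xi\perp P$ and $|\xi|=1$. In the appendix we construct a function
$$U_P(x)=r^k\psi(\theta),\qquad 0\le\theta\le\beta,$$
with the following properties.

\begin{enumerate}
\item[(a)] $\psi$ is $C^1$ and strictly decreasing, $\psi(0)=1$ and $\psi(\beta-\theta)=-\psi(\theta)$. Near $\theta=0$, $|\psi'|$ is comparable to $\theta^{1/3}$.
\item[(b)] $U_P$ is infinity subharmonic where $\theta<\beta$. Where $0<\theta<\beta$ it is smooth and infinity harmonic, with $|DU_P|=\Lambda(r,U_P)$.
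\item[(c)] Each streamline keeps $\xi$ fixed and runs from a point with $\theta=0$ to a point with $\theta=\beta$, both on one sphere $\partial B_\varrho$. Along it, $r$ is an increasing function of $|\psi(\theta)|$, and $\varrho/m\le r\le\varrho$.
\end{enumerate}

The exponent $\frac43$ enters only through the fact that $\beta>\frac\pi2$ if and only if $k<\frac43$.

\begin{proposition}\label{gap}
Let $1<k<\frac43$. There is no infinity harmonic function $u$ in $\R^n$ such that $\A_k[u]\le1$ in $\R^n\setminus\{0\}$, with equality at some point.
\end{proposition}

\begin{proof}
Suppose $u$ is such a function. Call a unit vector $P$ a \emph{crest} if $u(rP)=r^k$ for some $r>0$, and a \emph{trough} if $u(rP)=-r^k$ for some $r>0$. Replacing $u$ by $-u$ exchanges the two notions, so each statement below has a symmetric counterpart. On $E$ we have $k(k-1)b^2\le|x|^2\le k^2b^2$. Hence the part of $E$ where $|Du|$ lies in a compact subinterval of $(0,\infty)$ is compact.

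\smallskip

\emph{Step 1: there is a crest or a trough.} The function $\phi=s/b-(\log\lambda)^2$ attains a maximum on $E$. Since $V\phi=1/b\ne0$, Proposition \ref{contact} shows that $y=0$ there.

\smallskip

\emph{Step 2: if $u(r_0P)=r_0^k$, then $u(rP)=r^k$ for all $r\ge r_0$.} Let $\lambda_0=kr_0^{k-1}$ and fix $\lambda_1>\lambda_0$. With $\omega=x/|x|$, $\eta>0$ and $N$ large, maximize
$$\phi=\eta\log\lambda-|\omega-P|^2-Ny^4$$
over $\{x\in E:\ u\ge0,\ \lambda_0/2\le|Du|\le\lambda_1\}$. Comparing with $r_0P$, we see that at a maximum point
\begin{equation}\label{pen}
\lambda\ge\lambda_0\qquad\text{and}\qquad|\omega-P|^2+Ny^4\le\eta\log(\lambda_1/\lambda_0).
\end{equation}
In particular, $s$ is bounded below by a positive constant when $N$ is large.

Suppose that $\lambda<\lambda_1$ at this point, and take $\nu$ from Proposition \ref{contact}. Then $1-(\nu\cdot\omega)^2=k(k-1)y^2/|x|^2$, so $V\omega=O(y)$ and $V\phi=4Nsy^2+O(y)$. The condition $yV\phi=0$ now forces $y\le C/N$. Since $T\omega=Z\omega=0$, we find
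$$\LL\phi=(k-1)\eta+O(y+Ny^2)=(k-1)\eta+O(1/N),$$
which is positive for large $N$. This contradiction shows that $\lambda=\lambda_1$. Letting $N\to\infty$ and then $\eta\to0$ in \eqref{pen}, we get $u(rP)=r^k$ at the radius where $kr^{k-1}=\lambda_1$.

\smallskip

\emph{Step 3: in the same situation, $u\ge U_P$ where $r\ge r_0$ and $\theta\le\beta$.} Let $A>1$, define $\theta_A$ by $A\psi(\theta_A)=1$, and put $\Lambda_A(r,z)=A\Lambda(r,z/A)$. The function $\Lambda_A$ is smooth on $\{|z|\le r^k\}$, and $|Du|\le\Lambda_A(r,u)$ because $\A_k[u/A]\le1$. In a half-plane with $\xi$ fixed, consider
$$U^A=Ar^k\psi(\theta+\theta_A),\qquad 0\le\theta\le\beta-2\theta_A.$$
It satisfies $|U^A|\le r^k$ and $|DU^A|=\Lambda_A(r,U^A)$. By (c), each point of this sector with $r\ge r_0$ lies on a descending streamline of $U^A$ that starts on the axis at a radius not less than $r_0$. At the starting point $u=U^A$, by Step 2. Along the streamline, parametrized by arc length,
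$$\dot u\ge-\Lambda_A(r,u)\qquad\text{and}\qquad \dot U^A=-\Lambda_A(r,U^A).$$
Hence $u\ge U^A$, and we let $A\to1$.

By Step 2, a crest $P$ and a trough $Q$ can be compared on a common large sphere. Since $\psi>-1$ on $[0,\beta)$, we conclude that
\begin{equation}\label{sep}
P\cdot Q\le\cos\beta .
\end{equation}

\smallskip

\emph{Step 4: if $P$ is a crest and $v\perp P$ is a unit vector, then there is a trough $Q_\xi=\cos\beta\,P+\sin\beta\,\xi$ with $\xi\cdot v\ge0$.} After replacing $u$ by $\rho^{-k}u(\rho\,\cdot)$, we may assume that $r_0\le1/(4m)$.

We first check that the set $S=\{u=U_P\}$ is invariant under the flow of $DU_P$ in the region $\{r>r_0,\ 0<\theta<\beta\}$. By Bony's theorem \cite{Bo}, it suffices to show that $(x_1-c)\cdot DU_P(x_1)=0$ whenever a ball $\overline B_\rho(c)$ in this region meets $S$ only at $x_1\in\partial B_\rho(c)$. Suppose not, and let $\zeta=e^{-K|x-c|^2}-e^{-K\rho^2}$. For $K$ large, there is a small ball about $x_1$ such that, for all small $\delta>0$, the function $U_P+\delta\zeta$ has positive infinity Laplacian in the ball and lies strictly below $u$ on its boundary. Then $u-U_P-\delta\zeta$ has an interior minimum, which is impossible.

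By (c) and Step 2, if $u=U_P$ at a point with $\frac12\le r\le2$ and $0<\theta<\beta$, then its direction $\xi$ belongs to the closed set $\{\xi:\ u(2mQ_\xi)=-(2m)^k\}$. If our assertion fails, there is therefore $\gamma>0$ such that
\begin{equation}\label{side}
u>U_P\qquad\text{where}\quad\tfrac12\le r\le2,\quad0<\theta<\beta,\quad\xi\cdot v\ge-\gamma.
\end{equation}
Let $\mathcal C=\{\frac12<r<2,\ \theta<\rho\}$, with $\rho$ small. For small $\eta>0$, set
$$P'=\cos\eta\,P+\sin\eta\,v,\qquad \widetilde U(x)=(1+\eta)\,U_{P'}\Big(\frac{x+\eta P'}{1+\eta}\Big)-\eta .$$
The function $\widetilde U$ is infinity subharmonic in $\mathcal C$. Since $U_P$ is $C^1$, we have $\widetilde U=U_P+\eta J+o(\eta)$ uniformly on $\overline{\mathcal C}$, where
\begin{align*}
J&=r^k|\psi'(\theta)|\,\xi\cdot v+U_P+DU_P\cdot(P-x)-1\\
&=r^k|\psi'(\theta)|\,\xi\cdot v+\big[(1-k)r^k+kr^{k-1}-1\big]+O(\theta^{4/3}).
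\end{align*}
The bracket vanishes at $r=1$ and is negative elsewhere. On the two spherical ends of $\mathcal C$ we thus have $J\le C\rho^{1/3}-c$. On the part of the lateral boundary where $\xi\cdot v\le-\gamma$ we have $J\le-c\gamma\rho^{1/3}+C\rho^{4/3}$. Fix $\rho$ so small that both bounds are negative. On the rest of the lateral boundary, \eqref{side} holds.

Hence $\widetilde U<u$ on $\partial\mathcal C$ for small $\eta$, and by comparison $\widetilde U<u$ in $\mathcal C$. This is absurd, because $\widetilde U(P')=1\ge u(P')$.

\smallskip

\emph{Step 5: conclusion.} Suppose that $P$ and $P^*=\cos\theta\,P+\sin\theta\,v$ are distinct crests, with $0<\theta\le\pi$. Take the trough $Q_\xi$ given by Step 4. Since $\cos\beta<0$,
$$P^*\cdot Q_\xi\ge\cos\theta\cos\beta>\cos\beta,$$
which contradicts \eqref{sep}. So there is at most one crest and, by symmetry, at most one trough. By Step 1, we may assume that a crest exists. Step 4 gives a trough $Q_\xi$ and, applied again with $v=-\xi$, a second one. This contradiction completes the proof.
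\end{proof}

From now on we also use the following estimate, proved in \cite{ESa} for $n=2$ and in \cite[Theorem 1.1]{O} for $n\ge3$. There are $\alpha\in(0,\frac13]$ and $C$, depending only on $n$, such that every bounded infinity harmonic function in $B_1$ satisfies
\begin{equation}\label{C1a}
\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C\operatorname*{osc}_{B_1}u.
\end{equation}

\begin{theorem}[Sharp $C^{1,\frac13}$--regularity at critical points]\label{crit}
Let $u$ be infinity harmonic in $B_R\subset\R^n$. Its order of vanishing at the origin is either $1$ or at least $\frac43$. If $Du(0)=0$, then
$$\sup_{B_r}|u-u(0)|\le2e\,\Big(\frac rR\Big)^{4/3}\sup_{B_R}|u-u(0)|,\qquad 0<r<R.$$
\end{theorem}

\begin{proof}
Assume that $u(0)=0$, and suppose that the order is $k\in(1,\frac43)$. Let $h(r)=\max_{\partial B_r}\A_k[u]$. By \eqref{h and M}, $\log h(r)=o(|\log r|)$ as $r\to0$. By Theorem \ref{max pr}, $h(r)\le\max\{h(r_1),h(r_2)\}$ whenever $r_1<r<r_2$, so $h$ is monotone for small $r$. These two facts provide radii $r_j<j^{-2}$ with $h(jr_j)/h(r_j/j)\to1$. Thus $h(\rho r_j)/h(r_j)\to1$, locally uniformly in $\rho>0$.

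A subsequence of the functions
$$u_j(x)=\frac{u(r_jx)}{r_j^k\,h(r_j)}$$
converges locally uniformly to an infinity harmonic function $u_\infty$ in $\R^n$. For each $A>1$, the bounds $|u_j|\le Ar^k$ and $|Du_j|\le\Lambda_A(r,u_j)$ hold on any compact annulus when $j$ is large, and they pass to the limit. Hence $\A_k[u_\infty]\le1$. By \eqref{usc}, equality holds at some point of $\partial B_1$. This contradicts Proposition \ref{gap} and proves the first assertion.

If $Du(0)=0$, then \eqref{C1a} shows that the order exceeds $1$. It is therefore at least $\frac43$, and the estimate follows from \eqref{order}.
\end{proof}

Letting $R\to\infty$, we obtain a Liouville theorem, which Aronsson's function shows to be sharp.

\begin{corollary}
An infinity harmonic function in $\R^n$ that has a critical point and is $o(|x|^{4/3})$ at infinity is constant.
\end{corollary}

\section{The no-sign obstacle problem and $C^{1,\frac13}$--behavior at the free boundary}\label{S obs}

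Let $\Omega\subset B_1$ be open and let $f$ be continuous and bounded. We say that $u\in C(B_1)$ solves the no-sign obstacle problem if
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\Delta_\infty u=f(x) & \text{in }\Omega,\\
u=|Du|=0 & \text{in }B_1\setminus\Omega.
\end{array}\right.
\end{equation}
The second line includes the differentiability of $u$ at the points of $B_1\setminus\Omega$. The solutions studied in \cite{RTU} are of this kind, with $\Omega=\{u>0\}$, and $\Omega=B_1$ is allowed too. A test function at a point outside $\Omega$ has zero gradient, so \eqref{NS} implies that $|\Delta_\infty u|\le\sup|f|$ in $B_1$.

We start with two results that use only this bound. The first is a quantitative form of Jensen's uniqueness argument.

\begin{lemma}\label{stab}
Let $D\subset B_2$ be open, and let $w$ be Lipschitz in $\overline B_2$, with $|w|\le1$ and $|\Delta_\infty w|\le\varepsilon$ in $D$. If $h$ is the infinity harmonic function in $D$ that equals $w$ on $\partial D$, then $|w-h|\le C\varepsilon^{1/5}$.
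\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. Let $\eta=(4\varepsilon)^{1/5}$. Jensen's auxiliary equation (\cite{J}, see also \cite{Lq}) provides a viscosity solution $h_\eta\in C(\overline D)$ of
$$\min\{|Dh_\eta|-\eta,\,-\Delta_\infty h_\eta\}=0$$
with the same boundary values, and $h\le h_\eta\le h+C\eta$. The function $g=h_\eta-\eta h_\eta^2$ satisfies $\Delta_\infty g\le-\eta^5/2=-2\varepsilon$. Since $\Delta_\infty w\ge-\varepsilon$, the usual doubling of variables shows that $w-g$ attains its maximum on $\partial D$. Hence $w\le h+C\eta$. The same argument applies to $-w$.
\end{proof}

Fix $\alpha$ such that \eqref{C1a} holds in dimensions $n$ and $n+1$, and set $\alpha'=\alpha/12$.

\begin{proposition}\label{bounded}
Suppose that $|u|\le1$ and $|\Delta_\infty u|\le1$ in $B_1$. Then $\|u\|_{C^{1,\alpha'}(B_{3/4})}\le C(n)$. If $x_0\in B_{1/2}$ and $Du(x_0)=0$, then for every $k<\frac43$,
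$$|u(x)-u(x_0)|\le C(n,k)\,|x-x_0|^k\quad\text{in }B_1.$$
\end{proposition}

\begin{proof}
The function $u$ is locally Lipschitz, with a universal bound \cite[Corollary 2]{L}. Let $x_1\in B_{3/4}$. After rescaling, Lemma \ref{stab} shows that $u$ differs from its infinity harmonic replacement in a small ball $B_R(x_1)$ by at most $CR^{6/5}$. By \eqref{C1a}, $u$ is then within $C(R^{6/5}+R^{-\alpha}r^{1+\alpha})$ of an affine function in $B_r(x_1)$, for $r\le R/2$. For $R=r^{11/12}$ this error is at most $Cr^{1+\alpha'}$, and the first assertion follows from Campanato's criterion.

The second follows from a standard iteration (compare \cite[Section 3]{STU}). Choose $\rho<\frac12$ with $4e\rho^{4/3}\le\rho^k$. By $C^1$ compactness and Theorem \ref{crit}, there is $\varepsilon>0$ such that
$$|w|\le1,\quad |\Delta_\infty w|\le\varepsilon\ \text{ in }B_1,\quad w(0)=|Dw(0)|=0$$
imply $|w|\le\rho^k$ in $B_\rho$. Since $3k<4$, the function $\rho^{-k}w(\rho\,\cdot)$ satisfies the same hypotheses, and we can iterate.
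\end{proof}

The endpoint is not accessible in this way, because Theorem \ref{crit} loses a constant factor each time it is used. We rely instead on Theorem \ref{max pr}, which loses nothing.

\begin{theorem}[Sharp $C^{1,\frac13}$--regularity without a sign condition]\label{thm main}
Let $u$ solve \eqref{NS}, with $|u|\le1$ and $\|f\|_{C^{0,\gamma}(B_1)}\le1$ for some $\gamma\in(0,1]$. Let $x_0\in B_{1/2}$ be a free boundary point or, more generally, any point with $Du(x_0)=0$. Then
\begin{equation}\label{main est}
\sup_{B_r(x_0)}|u-u(x_0)|\le C\,r^{4/3},\qquad 0<r\le\tfrac12,
\end{equation}
where $C$ depends only on $n$ and $\gamma$.
\end{theorem}

\begin{proof}
We first treat the case $u(x_0)=0$. After a translation and a dilation, we may take $x_0=0$. Add a variable $t$, write $X=(x,t)\in\R^{n+1}$, and set
$$U(X)=u(x)-c_0|t|^{4/3},\qquad c_0^3=\tfrac{81}{64}f(0).$$
The function $-c_0|t|^{4/3}$ has infinity Laplacian $-f(0)$. By the theorem of sums, $\Delta_\infty U=f(x)-f(0)$ in $\Omega\times\R$. For $k\in[\frac54,\frac32]$, define
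$$m_k(r)=\max\Big\{3r^{4/3},\ r^k\max_{|X|=r}\A_k[U]\Big\}.$$
From \eqref{def amp} we see that $r^k\A_k$ is a Lipschitz function of $(z,r\lambda)$, uniformly in such $k$, and that
\begin{equation}\label{lip k}
|\log m_k(r)-\log m_{4/3}(r)|\le C\,|k-\tfrac43|.
\end{equation}

\smallskip

\emph{Step 1: an approximate maximum principle.} Let $\sigma=(\alpha')^2\gamma/100$ and $\varkappa=\sigma/4$. We claim that, for small $R$ and $R^{1+\varkappa}\le r_1\le r\le r_2\le R$,
\begin{equation}\label{approx}
\frac{m_k(r)}{r^k}\le(1+R^\varkappa)\max_{i=1,2}\frac{m_k(r_i)}{r_i^k}.
\end{equation}
Let $w(X)=R^{-4/3}U(RX)$ and $D=\{(x,t)\in B_2:\ Rx\in\Omega\}$. The two parts of Proposition \ref{bounded} give $\|w\|_{C^{1,\alpha'}(B_2)}\le R^{-\sigma}$ for small $R$. Also, $|\Delta_\infty w|\le2R^\gamma$ in $D$. By Lemma \ref{stab}, the infinity harmonic replacement $h$ of $w$ in $D$ satisfies $|w-h|\le CR^{\gamma/5-\sigma}$. Put
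$$\rho=R^{\alpha'\gamma/40},\qquad D'=\{X\in D:\ \dist(X,\partial D)>\rho\}.$$
On the ball of radius $\rho/2$ about a point of $\overline{D'}$, the $C^{0,\alpha'}$ seminorm of $Dh$ is at most $CR^{-\sigma}\rho^{-2}$, by \eqref{C1a}. Taking difference quotients with step $R^{\gamma/10}$, we obtain
$$|w-h|+|Dw-Dh|\le CR^{\alpha'\gamma/20-\sigma}\le R^{4\varkappa}\quad\text{in }\overline{D'}.$$
A point of $\overline B_1\setminus D'$ lies within distance $\rho$ of the set where $Rx\notin\Omega$. At such a point, the value and the gradient of $w$ differ from those of $-c_0|t|^{4/3}$ by at most $CR^{-\sigma}\rho^{\alpha'}\le R^{4\varkappa}$.

For $R^\varkappa\le|X|\le1$ and small $R$, it follows that
\begin{align*}
|\A_k[w]-\A_k[h]|&\le R^\varkappa|X|^{4/3-k} &&\text{in }\overline{D'},\\
\A_k[w]&\le3|X|^{4/3-k} &&\text{outside }D'.
\end{align*}
The function $|X|^{4/3-k}$ attains its maximum over an annulus on the boundary. So \eqref{approx} follows from Theorem \ref{max pr}, applied to $h$ in the set $D'\cap\{r_1/R<|X|<r_2/R\}$.

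\smallskip

\emph{Step 2: summing the errors.} For $r=e^{-\tau}$, let $H(\tau)=\log\big(m_{4/3}(r)/r^{4/3}\big)$. Then $H>0$. By Proposition \ref{bounded} and the rescaled gradient estimate, $H(\tau)/\tau\to0$ as $\tau\to\infty$, at a rate depending only on $n$. Let $\tau_j=(1+\varkappa)^{j/2}\tau_0$, with $\tau_0=\tau_0(n,\gamma)$ large, and let $p_j$ be the slope of the chord of $H$ over $[\tau_j,\tau_{j+1}]$. Then $|p_j|\le\frac1{12}$ and $p_j\to0$.

Let $p$ be the slope of the chord over $[\tau_j,\tau_{j+2}]$. Apply \eqref{approx} at the radii corresponding to $\tau_j,\tau_{j+1},\tau_{j+2}$, with $R=e^{-\tau_j}$ and $k=\frac43-p$. By \eqref{lip k}, $H(\tau_{j+1})$ exceeds the value of that chord by at most $C|p|+e^{-\varkappa\tau_j}$. The excess equals $c\,\tau_j(p_j-p_{j+1})$, where $c=c(\varkappa)>0$. Therefore
$$p_j-p_{j+1}\le\frac C{\tau_j}\big(|p_j|+|p_{j+1}|\big)+e^{-\varkappa\tau_j}.$$
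For $\tau_0$ large, the positive parts then satisfy
$$p_j^+\le\Big(1+\frac C{\tau_j}\Big)p_{j+1}^++2e^{-\varkappa\tau_j}.$$
Since $\sum1/\tau_j<\infty$ and $p_j\to0$, we conclude that $p_j^+\le Ce^{-\varkappa\tau_j}$. Hence
$$H(\tau_j)\le H(\tau_0)+\sum_{i\ge0}(\tau_{i+1}-\tau_i)\,p_i^+\le C.$$
By \eqref{approx} with $k=\frac43$, $H$ is also bounded between consecutive points $\tau_j$. In view of \eqref{amp bounds}, this proves \eqref{main est} when $u(x_0)=0$. The same argument applies to any such point in $B_{3/4}$.

\smallskip

\emph{Step 3: the remaining critical points.} If $u(x_0)\ne0$, then $x_0\in\Omega$. Let $d=\min\{\frac18,\dist(x_0,B_1\setminus\Omega)\}$. For $r\ge d$, \eqref{main est} is trivial if $d=\frac18$, and otherwise it follows from the case already proved, applied at a nearest point of $B_1\setminus\Omega$. Thus, for a suitable $C\ge1$, the function
$$x\mapsto\frac{u(x_0+dx)-u(x_0)}{C\,d^{4/3}}$$
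satisfies the hypotheses of the theorem with $\Omega=B_1$. It vanishes at the origin together with its gradient, so the first case gives \eqref{main est} for $r\le d/2$. The radii between $d/2$ and $d$ are covered by the estimate at $r=d$.
\end{proof}

We close with the corresponding gradient bound. In \cite{RTU} it is proved for nonnegative solutions, with the distance to the free boundary in place of the distance to the whole critical set.

\begin{corollary}
Under the assumptions of Theorem \ref{thm main},
$$|Du(x)|\le C\,\dist\big(x,\{Du=0\}\big)^{1/3},\qquad x\in B_{1/4}.$$
\end{corollary}

\begin{proof}
Let $d$ be the distance in question. If $d\ge\frac18$, use Proposition \ref{bounded}. If $0<d<\frac18$, then \eqref{main est} at a nearest critical point shows that the oscillation of $u$ in $B_d(x)$ is at most $Cd^{4/3}$. Now apply Proposition \ref{bounded} to a fixed multiple of $d^{-4/3}(u(x+d\,\cdot)-u(x))$.
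\end{proof}

\medskip

\begin{center}
{\sc Appendix: Two explicit examples}
\end{center}

\medskip

We first recall the homogeneous solutions of \cite{A}, in the form used in section \ref{S crit}. Identify $\R^2$ with $\mathbb C$, and note that $m^2=k\mu=1+\mu$. For $\lambda>0$ and $0\le\vartheta\le\pi/m$, with $b=b(\lambda)$ as in section \ref{S amp}, set
$$x=kb\,e^{-i\vartheta}\Big(\cos m\vartheta+\frac im\sin m\vartheta\Big),\qquad U=\lambda b\cos m\vartheta.$$
The polar angle $\theta$ of $x$ satisfies
$$\frac{d\theta}{d\vartheta}=\frac{(m^2-1)\sin^2m\vartheta}{m^2\cos^2m\vartheta+\sin^2m\vartheta},$$
and it increases from $0$ to $\beta$. So these formulas define a function $U=r^k\psi(\theta)$ in the sector $0\le\theta\le\beta$, smooth in its interior. From
$$x_\vartheta=-mb\sin(m\vartheta)\,e^{-i\vartheta},\qquad \lambda x_\lambda=\mu x,\qquad \lambda U_\lambda=m^2U$$
one checks that $DU=\lambda e^{-i\vartheta}$. The curves on which $\lambda$ is constant are thus streamlines, and $|DU|$ is constant along them. Hence $\Delta_\infty U=0$.

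Moreover, $s=b\cos m\vartheta$ and $r^2=ks^2+k(k-1)b^2$. This gives $|DU|=\Lambda(r,U)$, as well as (c) with $\varrho=kb$. Property (a) follows from the symmetry $\vartheta\mapsto\pi/m-\vartheta$, from the identity $\partial_\theta U=-\frac km\lambda b\sin m\vartheta$, and from the fact that $\theta$ is comparable to $\vartheta^3$ near $0$. Rotation about the axis $\theta=0$ does not change the infinity Laplacian, and produces $U_P$. On the axis, a test function touching from above has gradient $kr^{k-1}P$ and positive second derivative in the direction $P$. This completes the verification of (b).

\medskip

The second example shows that, in Theorem \ref{thm main}, H\"older continuity of $f$ cannot be replaced by continuity. In a small disc about the origin of $\R^2$, let
$$u=B\,|x_1|^{4/3}-A\,|x_2|^{4/3},\qquad A=\big|\log|x|\big|^{1/4},\quad B=(1+A^3)^{1/3},$$
with $u(0)=0$. The radial functions $A$ and $B$ have derivatives of order $j=1,2$ bounded by $CA^{-3}r^{-j}$. Off the axes, therefore,
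$$u_{x_1}=\tfrac43x_1^{1/3}\big(B+O(A^{-3})\big),\qquad u_{x_1x_1}=\tfrac49|x_1|^{-2/3}\big(B+O(A^{-3})\big).$$
The same formulas hold in $x_2$, with $-A$ in place of $B$, and $u_{x_1x_2}=O(A^{-3}r^{-2/3})$. It follows that
$$f:=\Delta_\infty u=\tfrac{64}{81}(B^3-A^3)+O(A^{-1})=\tfrac{64}{81}+O(A^{-1}).$$
The function $f$ extends continuously to the axes and to the origin, and it is positive in a small disc.

At a point with $x_1=0\ne x_2$, no test function touches $u$ from above, and one touching from below satisfies $\Delta_\infty\phi\le u_{x_2}^2u_{x_2x_2}=f-\frac{64}{81}B^3\le f$. The other axis is symmetric. So $u$ solves \eqref{NS} with $\Omega$ the punctured disc, and the origin is a free boundary point. Yet $u(x_1,0)/|x_1|^{4/3}\to\infty$ as $x_1\to0$. For continuous $f$, then, the endpoint estimate of \cite{RTU} fails without the sign condition, and the range of exponents in Proposition \ref{bounded} is optimal.

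\begin{thebibliography}{99}

\bibitem{ALS} J. Andersson, E. Lindgren and H. Shahgholian, \textit{Optimal regularity for the no-sign obstacle problem}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{ALT} D.J. Ara\'ujo, R. Leit\~ao and E.V. Teixeira, \textit{Infinity Laplacian equation with strong absorptions}, J. Funct. Anal. 270 (2016).

\bibitem{AS} D.J. Ara\'ujo and G.S. S\'a, \textit{Infinity Laplacian equations with singular absorptions}, arXiv:2101.05882.

\bibitem{A} G. Aronsson, \textit{On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984).

\bibitem{Ba} G. Barles, \textit{A weak Bernstein method for fully nonlinear elliptic equations}, Differential Integral Equations 4 (1991).

\bibitem{Bo} J.-M. Bony, \textit{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).

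\bibitem{CKS} L.A. Caffarelli, L. Karp and H. Shahgholian, \textit{Regularity of a free boundary with application to the Pompeiu problem}, Ann. of Math. 151 (2000).

\bibitem{CEG} M.G. Crandall, L.C. Evans and R.F. Gariepy, \textit{Optimal Lipschitz extensions and the infinity Laplacian}, Calc. Var. Partial Differential Equations 13 (2001).

\bibitem{CIL} M.G. Crandall, H. Ishii and P.-L. Lions, \textit{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{CF} G. Crasta and I. Fragal\`a, \textit{On the Dirichlet and Serrin problems for the inhomogeneous infinity Laplacian in convex domains: regularity and geometric results}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{E} L.C. Evans, \textit{Estimates for smooth absolutely minimizing Lipschitz extensions}, Electron. J. Differential Equations 1993, No. 3.

\bibitem{ESa} L.C. Evans and O. Savin, \textit{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations 32 (2008).

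\bibitem{ESm} L.C. Evans and C.K. Smart, \textit{Everywhere differentiability of infinity harmonic functions}, Calc. Var. Partial Differential Equations 42 (2011).

\bibitem{J} R. Jensen, \textit{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rational Mech. Anal. 123 (1993).

\bibitem{L} E. Lindgren, \textit{On the regularity of solutions of the inhomogeneous infinity Laplace equation}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{Lq} P. Lindqvist, \textit{Notes on the infinity-Laplace equation}, arXiv:1411.1278.

\bibitem{O} OpenAI, \textit{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{RTU} J.D. Rossi, E.V. Teixeira and J.M. Urbano, \textit{Optimal regularity at the free boundary for the infinity obstacle problem}, Interfaces Free Bound. 17 (2015); arXiv:1206.5652.

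\bibitem{STU} A. Sobral, E.V. Teixeira and J.M. Urbano, \textit{Qualitative-to-quantitative regularity for degenerate equations}, arXiv:2610.13137.

\bibitem{X} K. Xu, \textit{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
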